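\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{ltheorem}{Theorem}
\renewcommand{\theltheorem}{\Alph{ltheorem}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ca}{\mathcal{C}}
\newcommand{\Ri}{\mathcal{R}}
\newcommand{\Ht}{\mathsf{H}}
\newcommand{\Pe}{\mathsf{P}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[An exact formula for analytic capacity]{An exact formula for analytic capacity \\ ---a level set approach---}
\author{Claude}
\date{Autonomous unpublished manuscript}

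\begin{abstract}
Let $u_\mu$ be the logarithmic potential of a probability measure $\mu$ and let $N_\mu(c)$ count the components of $\{u_\mu<c\}$. We prove that the analytic capacity of every compact set $E\subset\C$ is given by
$$\log\gamma(E)=\max_{\supp\mu\subset E}\Big[\inf_{\C}u_\mu-\int_\R\big(N_\mu(c)-1\big)_+\,dc\Big],$$
with a unique maximizer when $\gamma(E)>0$. Tolsa's description of $\gamma$ by positive measures holds up to constants, while this one is an identity. We also obtain three results on singular integrals which involve no doubling or growth constants:
\begin{itemize}
\item[i)] A form of Melnikov's curvature identity in $L_p$ for every $0<p<\infty$.
\item[ii)] The transference of conjugate function inequalities, with their best constants, to the Cauchy transform of a measure.
\item[iii)] A Calder\'on-Zygmund decomposition of the underlying measure, which shows that its Cauchy transform controls its maximal odd singular integrals in $L_p$ for all $p>0$.
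\end{itemize}
The last result extends to Riesz transforms of codimension one in $\R^d$ for $p>\frac{d-2}{d-1}$.
\end{abstract}

\maketitle
\addtolength{\parskip}{+1ex}

\section*{\bf Introduction}

Calder\'on-Zygmund theory for nondoubling measures was built to a large extent in order to understand Painlev\'e's problem, which asks for a description of the compact sets $E\subset\C$ that are removable for bounded analytic functions. By Ahlfors \cite{Ah}, these are the null sets of the analytic capacity
$$\gamma(E)=\sup\big\{|f'(\infty)| : f\mbox{ analytic on }\C\setminus E,\ |f|\le1\big\}.$$
An admissible $f$ is the Cauchy transform of a complex distribution, whereas geometric information is carried by positive measures. Two theorems close this gap. Melnikov \cite{Me} found that the $L_2(\mu)$ norm of the Cauchy transform
$$\Ca\mu(z)=\int\frac{d\mu(w)}{z-w}$$
is computed by a positive quantity, the curvature of $\mu$; see also \cite{MV}. Tolsa \cite{To03} then proved that $\gamma(E)$ is comparable to the largest mass of a positive measure on $E$ with normalized linear growth and curvature. The real variable machinery behind these results is presented in \cite{ToB}, and Conde-Alonso and Parcet \cite{CP} showed that much of it can be phrased in terms of martingales. More recently, D\k{a}browski and Tolsa \cite{DT} characterized the measures with $L_2$-bounded Riesz transform in codimension one, and a proof that $\gamma$ is subadditive with constant one has appeared in \cite{Sub}.

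This theory describes $\gamma$ only up to constants. Its positivity is also tied to the exponent $2$, and polynomial growth is a standing hypothesis. In this paper we address these three restrictions. The quantity that takes the place of curvature is the number of components of the sublevel sets of the potential
$$u_\mu(z)=\int\log|z-w|\,d\mu(w).$$
Unless otherwise stated, measures are positive, finite and compactly supported.

\noindent\textbf{A. Analytic capacity.} The logarithmic capacity satisfies $\log\mathrm{cap}(E)=\max_\mu\inf_\C u_\mu$, where $\mu$ runs over the probability measures on $E$. It agrees with $\gamma(E)$ for connected sets. For disconnected sets it can be much larger: subsets of a line satisfy $\gamma(E)=|E|/4$ by \cite{Po}. Our main result identifies the exact correction. Let $N_\mu(c)\in\{0,1,\ldots,\infty\}$ be the number of components of the open set $\{u_\mu<c\}$. For a probability measure $\mu$, put
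$$\Ht(\mu)=\inf_\C u_\mu-\int_\R\big(N_\mu(c)-1\big)_+\,dc\ \in[-\infty,\infty).$$
When $u_\mu$ is a Morse function, $\Ht(\mu)$ is the sum of its values at the local minima minus the sum of its values at the saddles.

\begin{ltheorem}\label{thA}
Every nonempty compact set $E\subset\C$ satisfies
$$\log\gamma(E)=\max\big\{\Ht(\mu) : \mu\mbox{ is a probability measure on }E\big\}.$$
If $\gamma(E)>0$, the maximizer is unique. In particular, $E$ is not removable for bounded analytic functions if and only if it supports a probability measure $\mu$ such that $\int_{-\infty}^TN_\mu(c)\,dc<\infty$ for all $T\in\R$.
\end{ltheorem}

Thus every nonremovable set carries a canonical positive measure, which is to $\gamma$ what the equilibrium measure is to logarithmic capacity. The closest earlier work is Widom's theorem \cite{Wi}, which produces bounded analytic functions from the summability of the critical values of the Green function. That condition corresponds to taking the equilibrium measure above. It is sufficient for nonremovability, but far from necessary. Theorem \ref{thA} says that it becomes necessary and sufficient, and gives the exact value of $\gamma$, once the measure is allowed to vary. The exact formulas for general sets that we know of, such as Garabedian's duality \cite{Gb} or Melnikov's discrete formula \cite{Me}, involve analytic functions or complex coefficients.

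The proof does not use \cite{To03} or any singular integral estimate. Two of its ingredients are classical. One is the Garabedian function, which we use as in the Szeg\H{o} theorem for algebras with several representing measures \cite{AS}. The other is the relation between entropy and critical values that Carleson \cite{Ca} and Jones and Wolff \cite{JW} used for harmonic measure. We combine them with a comparison principle and a semicontinuity property of $N_\mu$, which reach arbitrary measures and arbitrary sets.

\noindent\textbf{B. Melnikov's identity in $L_p$.} Let $\mathcal{P}_\infty$ be the class of probability measures with a density in $C_c^\infty(\C)$. For these measures, Melnikov's identity says that $6\int|\Ca\mu|^2d\mu$ equals the curvature of $\mu$. It comes from symmetrizing a triple integral, an argument that is specific to the exponent $2$. To treat other exponents we tilt the potential. Given $a\in\C\setminus\{0\}$, let $n_\mu(a,c)$ be the number of \emph{bounded} components of $\{z:u_\mu(z)-\Re(az)<c\}$ and set
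$$\Pe_\mu(a)=\int_\R n_\mu(a,c)\,dc\ \ge0.$$
In the language of \cite{CEHM}, this is a total persistence.

\begin{ltheorem}\label{thB}
Let $\mu\in\mathcal{P}_\infty$. Then
$$\int\log|\Ca\mu|\,d\mu=-1-\Ht(\mu)\qquad\mbox{and}\qquad\int\log\Big|1-\frac{\Ca\mu}{a}\Big|\,d\mu=\Pe_\mu(a)\quad\mbox{for }a\ne0.$$
If $\varphi$ is subharmonic on $\C$ and $\varphi(0)>-\infty$, we have
$$\int\varphi(\Ca\mu)\,d\mu=\varphi(0)+\frac1{2\pi}\int_\C\Pe_\mu\,d(\Delta\varphi)\ \ge\ \varphi(0).$$
In particular, for every $0<p<\infty$,
$$\int|\Ca\mu|^p\,d\mu=\frac{p^2}{2\pi}\int_\C|a|^{p-2}\,\Pe_\mu(a)\,dA(a).$$
\end{ltheorem}

Theorems \ref{thA} and \ref{thB} place analytic capacity and curvature in a single scale. Curvature is the case $p=2$. Analytic capacity is governed exactly by the geometric mean of $|\Ca\mu|$, which is the limit $p\to0$; see corollary \ref{cor.entropy}.

\noindent\textbf{C. Best constants.} By theorem \ref{thB}, the distribution of $\Ca\mu$ under $\mu$ is a Jensen measure for the origin. So is the distribution on the unit circle of a polynomial that vanishes at $0$. The two classes turn out to obey the same integral inequalities.

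\begin{ltheorem}\label{thC}
For every continuous $\varphi:\C\to\R$,
$$\inf_{\mu\in\mathcal{P}_\infty}\int\varphi(\Ca\mu)\,d\mu=\inf\Big\{\frac1{2\pi}\int_0^{2\pi}\varphi(f(e^{it}))\,dt : f\mbox{ polynomial},\ f(0)=0\Big\}.$$
\end{ltheorem}

For instance, Pichorides' theorem \cite{Pi} gives for $1<p<\infty$ and $p^*=\max\{p,p'\}$ that
$$\|\Im\Ca\mu\|_{L_p(\mu)}\le\cot\Big(\frac{\pi}{2p^*}\Big)\|\Re\Ca\mu\|_{L_p(\mu)},$$
and the constant cannot be lowered. The inequalities of Kolmogorov and Zygmund transfer in the same way.

\noindent\textbf{D. Singular integrals without growth.} For analytic functions, the boundary values control the maximal function in $L_p$ for all $p>0$. Theorem \ref{thC} suggests a counterpart for measures, which we prove in every dimension $d\ge2$. Set
$$\Ri\mu(x)=\int\frac{x-y}{|x-y|^d}\,d\mu(y),\qquad M\mu(x)=\sup_{r>0}\frac{|\mu|(B(x,r))}{r^{d-1}}.$$
For $d=2$, $\Ri\mu$ is the complex conjugate of $\Ca\mu$. Given an odd kernel $k$ with $|\nabla^jk(x)|\lesssim|x|^{1-d-j}$ for $j=0,1,2$, write
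$$T_*\mu(x)=\sup_{\varepsilon>0}\Big|\int_{|x-y|>\varepsilon}k(x-y)\,d\mu(y)\Big|.$$
Let $q=\frac{d-2}{d-1}$ be the exponent of Stein and Weiss \cite{SW}. Put $\Phi(s)=\int_1^{\max\{s,1\}}t^{q-1}dt$, so that $\Phi=\log^+$ in the plane.

\begin{ltheorem}\label{thD}
Let $\mu$ be a measure on $\R^d$ with a bounded density.
\begin{itemize}
\item[\emph{i)}] For each $\lambda>0$ there exist a Borel set $G$ and a measure $\omega$ such that
$$\mu|_G\le\omega,\qquad\|\Ri\omega\|_{L_\infty(\R^d)}\lesssim_d\lambda,\qquad\mu(\R^d\setminus G)\lesssim_d\int\Phi\Big(\frac{|\Ri\mu|}{\lambda}\Big)d\mu.$$
\item[\emph{ii)}] For $q<p<\infty$ we have
$$\|T_*\mu\|_{L_p(\mu)}+\|M\mu\|_{L_p(\mu)}\lesssim_{d,p,k}\|\Ri\mu\|_{L_p(\mu)}.$$
\end{itemize}
\end{ltheorem}

The bound on the density is a qualitative assumption and does not enter the constants. The good part $\mu|_G$ has polynomial growth and an $L_2$-bounded Riesz transform, so it falls within the scope of \cite{CP,ToB}. Under a growth condition, the case $p=2$ belongs to the theory developed in \cite{AT,DT,To04}, which we use to handle general kernels. What is new is the range of exponents, which in the plane includes every $p>0$, and the logarithmic endpoint in i). The proof adapts the variational argument of Eiderman, Nazarov and Volberg \cite{ENV}.

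\section{\bf Level sets and analytic capacity}\label{sec1}

We begin with two observations. If $N_\mu(c)\ge k$, then $N_\mu(c')\ge k$ for all $c'<c$ close enough to $c$, so $N_\mu$ is measurable. If $\mu$ is a probability measure on $\{|z|\le R\}$, then $u_\mu\le\log2R$ on that disc and $u_\mu$ is radially increasing outside it. Hence $N_\mu(c)=1$ for $c>\log2R$, and
\begin{equation}\label{eq.H}
\Ht(\mu)=T-\int_{-\infty}^TN_\mu(c)\,dc\qquad\mbox{for every }T>\log2R.
\end{equation}

Call a set $K$ \emph{regular} if it is a union of finitely many disjoint closed Jordan domains $K_1,\ldots,K_n$ with analytic boundaries. Put $\Omega=\C\setminus K$. We orient each $\partial K_i$ counterclockwise, and $\partial_{\mathbf n}$ is the normal derivative pointing into $\Omega$. Given $b\in\R^n$, let $w_b$ be the continuous function on $\C$ which equals $b_i$ on $K_i$, is harmonic on $\Omega$, and for which $w_b-\log|z|$ is bounded near $\infty$. Thus
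$$w_b=g+\sum_ib_ih_i,$$
where $g$ is the Green function with pole at $\infty$ and $h_i$ is the harmonic measure of $\partial K_i$. By reflection, $F_b=2\partial w_b$ extends analytically from $\Omega$ across $\partial K$. It satisfies $F_b(z)=1/z+O(|z|^{-2})$ at infinity and
\begin{equation}\label{eq.flux}
F_b\,dz=i\sigma_b\,ds\quad\mbox{on }\partial K,\qquad\mbox{where }\sigma_b=\partial_{\mathbf n}w_b.
\end{equation}
We say that $b$ is \emph{admissible} if $\sigma_b\ge0$ on $\partial K$. In that case $d\mu_b=\sigma_b\,ds/2\pi$ is a probability measure and $w_b=u_{\mu_b}+\beta_b$ for some constant $\beta_b$. Constant vectors are admissible, since $\partial_{\mathbf n}g>0$ by Hopf's lemma.

\begin{lemma}\label{lem.entropy}
If $b$ is admissible, then $\Ht(\mu_b)=-\int\log\sigma_b\,d\mu_b$.
\end{lemma}

\begin{proof}
Assume first that $\sigma_b>0$, and let $\zeta_1,\ldots,\zeta_m$ be the zeros of $F_b$ in $\Omega$, repeated according to multiplicity. Take $c$ different from all the numbers $b_i$ and $w_b(\zeta_j)$, and let $D$ be a component of $\{w_b<c\}$. Since $w_b$ is subharmonic, $D$ has no holes, so it is a smooth Jordan domain. The form $F_b\,dz/i$ is positive along $\partial D$ and along each $\partial K_i$. Hence $F_b$ has winding number $-1$ along each of these curves, and the argument principle gives
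$$\#\{j:\zeta_j\in D\}=\#\{i:K_i\subset D\}-1.$$
Summing over $D$, we see that $\{w_b<c\}$ has $\#\{i:b_i<c\}-\#\{j:w_b(\zeta_j)<c\}$ components. In particular $m=n-1$, and \eqref{eq.H} yields
$$\Ht(\mu_b)+\beta_b=\sum_ib_i-\sum_jw_b(\zeta_j).$$

Now apply Green's formula to $w_b$ and $\log|F_b|$ in $\Omega\cap\{|z|<R\}$ and let $R\to\infty$. On the outer circle we have $w_b=\log R+\beta_b+O(1/R)$ and $\log|F_b|=-\log R+O(1/R)$, so its contribution tends to $-2\pi\beta_b$. The winding numbers above give $\int_{\partial K_i}\partial_{\mathbf n}\log|F_b|\,ds=-2\pi$, and $|F_b|=\sigma_b$ on $\partial K$. Therefore
$$\sum_jw_b(\zeta_j)=-\beta_b+\sum_ib_i+\int\log\sigma_b\,d\mu_b.$$
The last two displays prove the lemma when $\sigma_b>0$.

In general, replace $b$ by $(1-\varepsilon)b$, whose flux $(1-\varepsilon)\sigma_b+\varepsilon\partial_{\mathbf n}g$ is strictly positive. The right hand side of the identity is continuous as $\varepsilon\to0$. For the left hand side, the minimum principle shows that every component of $\{w_b<c\}$ contains some $K_i$. Let $d_{ij}$ be the infimum of $\max_\Gamma w_b$ over the paths $\Gamma$ joining $K_i$ to $K_j$. The components then correspond to the classes of $\{i:b_i<c\}$ under the relation $d_{ij}<c$. The numbers $b_i$, $d_{ij}$ and $\beta_b$ depend continuously on $b$, so $\Ht(\mu_{(1-\varepsilon)b})\to\Ht(\mu_b)$ by dominated convergence in \eqref{eq.H}.
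\end{proof}

We now recall Garabedian's theorem, see \cite{Gb}, \cite[chapter I]{Gn} or \cite[chapter 13]{Be}. For a regular set $K$ there are functions $f$ and $\psi$, analytic on a neighborhood of $\overline\Omega\cup\{\infty\}$, with the following properties:
\begin{itemize}
\item $f(z)=\gamma(K)/z+O(|z|^{-2})$ and $\psi(\infty)=1$.
\item $f\psi\,dz=i|\psi|\,ds$ on $\partial K$.
\item $\psi$ has no zeros on $\overline\Omega$ and has a single valued logarithm there.
\end{itemize}
In particular $d\varsigma_K=|\psi|\,ds/(2\pi\gamma(K))$ is a probability measure on $\partial K$. We write $\mathrm{D}(\mu\,|\,\varsigma)=\int\log(d\mu/d\varsigma)\,d\mu\ge0$ for the relative entropy.

\begin{lemma}\label{lem.garabedian}
For every admissible $b$,
$$\Ht(\mu_b)=\log\gamma(K)-\mathrm{D}(\mu_b\,|\,\varsigma_K).$$
Moreover $\varsigma_K=\mu_b$ for some admissible $b$, so that $\Ht(\varsigma_K)=\log\gamma(K)$.
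\end{lemma}

\begin{proof}
Choose the branch with $\log\psi(\infty)=0$. Then $F_b\log\psi$ is analytic on $\overline\Omega$ and is $O(|z|^{-2})$ at infinity, so its integral over $\partial K$ vanishes. By \eqref{eq.flux} this gives $\int\log|\psi|\,d\mu_b=0$. Consequently
$$\mathrm{D}(\mu_b\,|\,\varsigma_K)=\int\log\frac{\gamma(K)\sigma_b}{|\psi|}\,d\mu_b=\log\gamma(K)+\int\log\sigma_b\,d\mu_b,$$
and lemma \ref{lem.entropy} proves the first assertion.

The form $f\psi\,dz/\gamma(K)$ is purely imaginary along $\partial K$. The real part of its primitive is therefore single valued in $\Omega$ and constant on each $\partial K_i$, and it equals $\log|z|+O(1)$ at infinity. Hence it is some $w_b$, with $\sigma_b=|\psi|/\gamma(K)$.
\end{proof}

The next lemma compares an arbitrary measure with the finite dimensional family $\{\mu_b\}$.

\begin{lemma}\label{lem.comparison}
Let $\mu$ be a probability measure supported in the interior of a regular set $K$, with $\Ht(\mu)>-\infty$. Then there is an admissible $b$ such that
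$$w_b\le u_\mu\ \mbox{ on }\C,\qquad\beta_b\le0,\qquad\Ht(\mu)\le\Ht(\mu_b)+\beta_b.$$
\end{lemma}

\begin{proof}
The numbers $a_i=\inf_{K_i}u_\mu$ are finite. The admissible vectors with $b_i\le a_i$ for all $i$ form a closed set, which contains a constant vector. Choose $b$ in this set with $\sum_ib_i$ maximal. We claim that
\begin{equation}\label{eq.contact}
\sigma_b>0\ \mbox{ on }\partial K_i\quad\Longrightarrow\quad b_i=a_i.
\end{equation}
Indeed, increasing $b_i$ by $t$ adds $t\,\partial_{\mathbf n}h_i$ to $\sigma_b$, and $\partial_{\mathbf n}h_i\ge0$ on $\partial K_j$ for $j\ne i$. If \eqref{eq.contact} failed, a small $t>0$ would contradict maximality.

We have $w_b\le u_\mu$ on $K$. The difference $u_\mu-w_b$ is continuous on $\overline\Omega$ and harmonic on $\Omega\cup\{\infty\}$. Hence $w_b\le u_\mu$ everywhere, and evaluating the difference at infinity gives $\beta_b\le0$.

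Let $D$ be a component of $\{w_b<c\}$. It contains at least one of the sets $K_i$, and we choose among them one with least $b_i$. By the minimum principle $w_b\ge b_i$ on $D$. The inequality is strict on $D\cap\Omega$, because $w_b$ is harmonic and nonconstant on the connected set $\Omega$. Since $D$ is a neighborhood of $K_i$, Hopf's lemma gives $\sigma_b>0$ on $\partial K_i$. By \eqref{eq.contact} we get $a_i=b_i<c$, so $D$ meets $\{u_\mu<c\}$.

As $\{u_\mu<c\}\subset\{w_b<c\}$, each such $D$ contains a component of $\{u_\mu<c\}$. This proves $N_{\mu_b}(c-\beta_b)\le N_\mu(c)$ for every $c$, and \eqref{eq.H} gives the last assertion.
\end{proof}

\begin{lemma}\label{lem.usc}
Let $\mu_j$ be probability measures supported in a fixed disc and converging weakly to $\mu$. Then $\Ht(\mu)\ge\limsup_j\Ht(\mu_j)$.
\end{lemma}

\begin{proof}
Write $u_j=u_{\mu_j}$ and $u=u_\mu$. The functions $u_j$ are locally uniformly bounded above, they converge to $u$ in $L_1^{\mathrm{loc}}$, and $\limsup_ju_j\le u$ pointwise. Put $\widetilde N=\liminf_jN_{\mu_j}$. Suppose that $z_1,\ldots,z_k$ lie in different components of $\{u<c\}$, and let $\varepsilon>0$ be so small that $u(z_i)<c-\varepsilon$ for all $i$. We claim that $\widetilde N(c-\varepsilon)\ge k$.

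For large $j$ all the points $z_i$ belong to $\{u_j<c-\varepsilon\}$. If the claim fails, then along a subsequence two of them, say $z_1$ and $z_2$, are joined by a path $\Gamma_j\subset\{u_j<c-\varepsilon\}$. These paths stay in a fixed disc. We may thus assume that they converge in the Hausdorff metric to a continuum $\Gamma$ containing $z_1$ and $z_2$.

Let $\rho=|z_1-z_2|/2$. For $\zeta\in\Gamma_j$, the path $\Gamma_j$ meets every circle of radius less than $\rho$ centered at $\zeta$. The Beurling-Nevanlinna estimate \cite[section 4.5]{Ra} gives
$$u_j(z)\le c-\varepsilon+C\Big(\frac{|z-\zeta|}{\rho}\Big)^{1/2}\qquad\mbox{for }|z-\zeta|<\rho,$$
with $C$ independent of $j$ and $\zeta$. Hence $u_j\le c-\varepsilon/2$ on a fixed neighborhood of $\Gamma$ for all large $j$. The same bound holds there for $u$ almost everywhere, and then everywhere by subharmonicity. So $z_1$ and $z_2$ lie in one component of $\{u<c\}$, a contradiction.

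We have shown that $N_\mu(c)\ge k$ implies $\widetilde N\ge k$ on some interval $(c-\varepsilon_0,c)$. For each $k$, only countably many $c$ can have this last property together with $\widetilde N(c)<k$. Thus $N_\mu\le\widetilde N$ almost everywhere, and we conclude by Fatou's lemma in \eqref{eq.H}.
\end{proof}

\begin{proof}[Proof of theorem \ref{thA}]
Let $\Omega_E$ be the unbounded component of $\C\setminus E$. Choose a decreasing sequence of regular sets $K^j$ whose interiors contain $\C\setminus\Omega_E$ and whose intersection is $\C\setminus\Omega_E$. By normal families, $\gamma(K^j)\to\gamma(E)$.

Let $\mu$ be a probability measure on $E$ with $\Ht(\mu)>-\infty$. Lemmas \ref{lem.comparison} and \ref{lem.garabedian} provide probability measures $\mu_j$ on $\partial K^j$ and constants $\beta_j\le0$ such that
\begin{equation}\label{eq.chain}
u_{\mu_j}+\beta_j\le u_\mu\qquad\mbox{and}\qquad\Ht(\mu)\le\log\gamma(K^j)-\mathrm{D}(\mu_j\,|\,\varsigma_{K^j})+\beta_j.
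\end{equation}
Letting $j\to\infty$ gives $\Ht(\mu)\le\log\gamma(E)$. On the other hand, after passing to a subsequence, $\varsigma_{K^j}$ converges weakly to a probability measure $\varsigma$ on $\partial\Omega_E\subset E$. Lemmas \ref{lem.usc} and \ref{lem.garabedian} give $\Ht(\varsigma)\ge\log\gamma(E)$. This proves the formula, and the removability criterion follows from \eqref{eq.H}.

Assume now that $\gamma(E)>0$ and let $\mu$ be any maximizer. Then \eqref{eq.chain} forces $\beta_j\to0$ and $\mathrm{D}(\mu_j\,|\,\varsigma_{K^j})\to0$. By Pinsker's inequality $\|\mu_j-\varsigma_{K^j}\|\to0$, so $\mu_j\to\varsigma$ weakly. The first inequality in \eqref{eq.chain} now gives $u_\varsigma\le u_\mu$ almost everywhere, and hence everywhere.

The difference $u_\mu-u_\varsigma$ is nonnegative and harmonic on $\Omega_E\cup\{\infty\}$, and it vanishes at $\infty$. So it vanishes on $\Omega_E$. A connected open set is not thin at any of its boundary points \cite[section 3.8]{Ra}, and therefore $u_\mu=u_\varsigma$ on $\partial\Omega_E\supset\supp\varsigma$. The measure $\varsigma$ has finite energy, because $\inf u_\varsigma\ge\Ht(\varsigma)>-\infty$. The domination principle \cite[theorem II.3.2]{ST} then extends the inequality $u_\mu\le u_\varsigma$ from $\supp\varsigma$ to the whole plane. Thus $u_\mu=u_\varsigma$ and $\mu=\varsigma$.
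\end{proof}

\begin{remark}
Uniqueness shows that $\varsigma_{K^j}$ converges to the maximizer along every sequence $K^j$ as above. It also shows that the maximizer inherits the symmetries of $E$. As an illustration, let $E=[-1,-k]\cup[k,1]$ and let $\mu$ be its equilibrium measure. Here $\inf u_\mu=\log(\frac12\sqrt{1-k^2})$, and $N_\mu=2$ on an interval of length $\frac12\log\frac{1+k}{1-k}$. Hence $e^{\Ht(\mu)}=(1-k)/2=|E|/4$, in agreement with \cite{Po}.
\end{remark}

\begin{remark}
Theorem \ref{thA} is potential theoretic, and it does not replace the metric description in \cite{To03}. In particular, it does not decide whether positive Favard length implies positive analytic capacity. That half of Vitushkin's conjecture remains open, see \cite{CDD}.
\end{remark}

\section{\bf The distribution of the Cauchy transform}\label{sec2}

We obtain theorem \ref{thB} by integrating the curvature of the level curves of the tilted potential.

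\begin{proof}[Proof of theorem \ref{thB}]
Fix $a\in\C$ and put $v=u_\mu-\Re(az)$ and $F=2\partial v=\Ca\mu-a$. Then $v$ is smooth, $\Delta v=2\pi\mu$ and $|\nabla v|=|F|$. Let $D$ be a smooth bounded domain containing $\supp\mu$ such that $F\ne0$ on $\partial D$. For a constant $\rho>0$, set $L_\varepsilon=\frac12\log\big((|\nabla v|^2+\varepsilon)/\rho^2\big)$. We have
$$\operatorname{div}(L_\varepsilon\nabla v)=L_\varepsilon\Delta v+\frac{\nabla^2v(\nabla v,\nabla v)}{|\nabla v|^2+\varepsilon}.$$
The last term is bounded uniformly in $\varepsilon$. Where $\nabla v\ne0$ it converges to $\Delta v-|\nabla v|\kappa$ as $\varepsilon\to0$, with $\kappa=\operatorname{div}(\nabla v/|\nabla v|)$ the curvature of the level curves. It vanishes on $\{\nabla v=0\}$, and so does $\Delta v$ almost everywhere on that set. Integrating over $D$ and using the coarea formula, we get
\begin{equation}\label{eq.coarea}
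2\pi\int\log\frac{|F|}{\rho}\,d\mu=\int_{\partial D}\log\frac{|F|}{\rho}\,\partial_{\mathbf n}v\,ds-2\pi+\int_\R\Big(\int_{D\cap\{v=c\}}\kappa\,ds\Big)dc,
\end{equation}
where $\mathbf n$ is the outer normal of $D$.

By Sard's theorem we need only consider regular values $c$. Orient $\{v=c\}$ so that $\{v<c\}$ lies to its left; then $\kappa\,ds=-d\arg F$. By the maximum principle, $v<c$ inside each closed level curve. Thus the closed level curves are exactly the boundaries of the bounded components of $\{v<c\}$, and each of them has total curvature $2\pi$.

For $a=0$, take $\rho=1$ and $D=\{v<T\}$ with $T$ large. On $\partial D$ we have $\log|F|=-T+o(1)$, and $\partial_{\mathbf n}v\,ds$ is positive with total mass $2\pi$. Hence
$$\int\log|\Ca\mu|\,d\mu=-T-1+\int_{-\infty}^TN_\mu(c)\,dc+o(1).$$
The first identity follows from \eqref{eq.H} as $T\to\infty$.

For $a\ne0$, take $\rho=|a|$ and let $D$ be a large open disc outside which $|\Ca\mu|\le|a|/2$. There we use the principal branch of $\log(1-\Ca\mu/a)$. Its imaginary part $\theta$ tends to $0$ at infinity, and $\kappa\,ds=-d\theta$ outside $D$.

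For a fixed regular value $c$, the set $\{v=c\}$ meets every sufficiently large circle at exactly two points. So it consists of $n_\mu(a,c)$ closed curves and one unbounded curve. The latter has total curvature $0$. To see this, close it up with an arc of a large circle and apply the theorem of turning tangents: the arc contributes $\pi+o(1)$ and each of the two corners contributes $\pi/2+o(1)$. Subtracting the part of the level set that lies outside $D$, we find for almost every $c$ that
$$\int_{D\cap\{v=c\}}\kappa\,ds=2\pi n_\mu(a,c)+\sum_{\mathrm{entries}}\theta-\sum_{\mathrm{exits}}\theta.$$
The sums run over the points where the level set enters and leaves $D$. These are the points where $v$ increases and decreases, respectively, along the counterclockwise circle $\partial D$. So the integral in $c$ of the last two terms is $\int_{\partial D}\theta\,dv$. Since $F\,dz=dv+i\,\partial_{\mathbf n}v\,ds$ on $\partial D$, identity \eqref{eq.coarea} becomes
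$$2\pi\int\log\Big|1-\frac{\Ca\mu}{a}\Big|\,d\mu=\Im\int_{\partial D}(\Ca\mu-a)\log\Big(1-\frac{\Ca\mu}{a}\Big)dz-2\pi+2\pi\Pe_\mu(a).$$
The integrand on the right is analytic outside $D$ and equals $1/z+O(|z|^{-2})$. Its integral is $2\pi i$, which proves the second identity.

Let $r_0=\sup_\C|\Ca\mu|$. If $|a|>r_0$, then $v$ has no critical points and $\Pe_\mu(a)=0$. Expanding the logarithm in powers of $1/a$, we obtain $\int(\Ca\mu)^kd\mu=0$ for all $k\ge1$. Hence $\int h(\Ca\mu)\,d\mu=h(0)$ whenever $h$ is harmonic on a disc $\{|w|<r\}$ with $r>r_0$. On such a disc, a subharmonic $\varphi$ has a Riesz decomposition
$$\varphi(w)=h(w)+\frac1{2\pi}\int_{|a|\le r}\log|w-a|\,d(\Delta\varphi)(a).$$
Substituting $w=\Ca\mu$ and integrating gives the third identity. The last one is the case $\varphi(w)=|w|^p$.
\end{proof}

For an open set $U$, let $\gamma(U)$ be the supremum of $\gamma$ over its compact subsets.

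\begin{corollary}\label{cor.entropy}
Every bounded nonempty open set $U\subset\C$ satisfies
$$\gamma(U)=\frac1e\,\sup\Big\{\exp\Big(-\int\log|\Ca\mu|\,d\mu\Big) : \mu\in\mathcal{P}_\infty,\ \supp\mu\subset U\Big\}.$$
\end{corollary}

\begin{proof}
By theorem \ref{thB} the right hand side is $\sup_\mu e^{\Ht(\mu)}$, which is at most $\gamma(U)$ by theorem \ref{thA}. Conversely, given a compact $E\subset U$, choose a regular $K\supset E$ with $\partial K\subset U$. The potential $w$ of $\varsigma_K$ equals a constant $b_i$ on $K_i$ and has positive normal derivative on $\partial K$. For small $\varepsilon$, the component $D_i$ of $\{w<b_i+4\varepsilon\}$ containing $K_i$ is the union of $K_i$ and a thin collar in $U$ without critical points.

Let $\chi$ be smooth and convex, equal to $2\varepsilon$ on $(-\infty,\varepsilon]$ and to the identity on $[3\varepsilon,\infty)$. Replace $w$ by $b_i+\chi(w-b_i)$ on each $D_i$. The result is the potential of some $\mu\in\mathcal{P}_\infty$ supported in $U$. Each component of a sublevel set of $w$ is preserved, deleted, or shrunk to a connected set. Hence $N_\mu\le N_{\varsigma_K}$ and $\Ht(\mu)\ge\log\gamma(K)\ge\log\gamma(E)$.
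\end{proof}

For theorem \ref{thC} we need to produce many distributions of Cauchy transforms. We do so by scattering small copies of given measures over a disc. Constructions by nested discs have been used for other purposes, for instance in \cite{JN}.

\begin{proof}[Proof of theorem \ref{thC}]
Let $\varphi_*$ be the largest subharmonic minorant of $\varphi$, or $-\infty$ if there is none. By the disc formula of Poletsky \cite{Pl} and Bu and Schachermayer \cite{BS}, the infimum over polynomials equals $\varphi_*(0)$. Define
$$\widehat\varphi(w)=\inf_{\mu\in\mathcal{P}_\infty}\int\varphi(w+\Ca\mu)\,d\mu.$$
Theorem \ref{thB} gives $\widehat\varphi\ge\varphi_*$. Large dilates of a fixed measure have uniformly small Cauchy transforms, so $\widehat\varphi\le\varphi$. Also, $\widehat\varphi$ is upper semicontinuous, as an infimum of continuous functions. To conclude that $\widehat\varphi=\varphi_*$, it remains to show that $\widehat\varphi(w)$ is at most the area mean of $h$ over $B$ whenever $B=\overline{B}(w,r)$ and $h$ is continuous with $h>\widehat\varphi$ on $B$.

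By compactness there are $\mu_1,\ldots,\mu_\ell\in\mathcal{P}_\infty$ such that each $w'\in B$ satisfies $\int\varphi(w'+\Ca\mu_i)\,d\mu_i<h(w')$ for some $i$. Let $\nu$ be normalized area on $\{|z|<1/r\}$. On this disc $\Ca\nu(z)=r^2\bar z$, so $w+\Ca\nu$ is uniformly distributed over $B$ under $\nu$. Let $z_1,\ldots,z_n$ be the points of $\delta\mathbb{Z}^2$ in the disc, so that $n\sim_r\delta^{-2}$. For each $\alpha$, let $i(\alpha)$ be an index associated with $w'=w+\Ca\nu(z_\alpha)$. Let $\mu^\alpha$ be the image of $\mu_{i(\alpha)}/n$ under $\zeta\mapsto z_\alpha+\zeta/n$, and put $\mu=\sum_\alpha\mu^\alpha\in\mathcal{P}_\infty$.

The scaling gives $\Ca\mu^\alpha(z_\alpha+\zeta/n)=\Ca\mu_{i(\alpha)}(\zeta)$. Each $\mu^\alpha$ lives within distance $O(\delta^2)$ of $z_\alpha$. Therefore, as $\delta\to0$, we have on $\supp\mu^\alpha$
$$\sum_{\alpha'\ne\alpha}\Ca\mu^{\alpha'}=\frac1n\sum_{\alpha'\ne\alpha}\frac{1}{z_\alpha-z_{\alpha'}}+o(1)=\Ca\nu(z_\alpha)+o(1),$$
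uniformly in $\alpha$. It follows that
$$\widehat\varphi(w)\le\int\varphi(w+\Ca\mu)\,d\mu\le\frac1n\sum_\alpha h\big(w+\Ca\nu(z_\alpha)\big)+o(1),$$
and the right hand side converges to the mean of $h$ over $B$.
\end{proof}

\section{\bf A Calder\'on-Zygmund decomposition of the measure}\label{sec3}

We now work in $\R^d$, and $\langle f\rangle_B$ denotes the Lebesgue average over a ball $B$. We shall use the following known facts. Suppose that $\omega$ is a measure with $\|\Ri\omega\|_{L_\infty(\R^d)}\lesssim1$. Then $\omega(B(x,r))\lesssim r^{d-1}$, and the Riesz transform is bounded on $L_2(\omega)$ by the nonhomogeneous $T1$ theorem \cite{NTV03}. So is the singular integral with kernel $k$, by \cite{DT,Gi}; the planar case goes back to \cite{To04}. By \cite{NTV98}, see also \cite[chapter 2]{ToB}, the operator $\mathcal{T}=T_*+M$ satisfies
\begin{equation}\label{eq.CZ}
\omega\big(\{\mathcal{T}\tau>t\}\big)\lesssim\frac{\|\tau\|}{t}\qquad\mbox{and}\qquad\|\mathcal{T}(f\omega)\|_{L_s(\omega)}\lesssim_s\|f\|_{L_s(\omega)}
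\end{equation}
for finite signed measures $\tau$ and $1<s<\infty$. In part i) of theorem \ref{thD} we need \eqref{eq.CZ} only for the Riesz kernel.

Given a measure $\nu$ with bounded density, let $u$ be its logarithmic potential if $d=2$ and its negative Newtonian potential if $d\ge3$, normalized so that $\nabla u=\Ri\nu$. It is subharmonic, of class $C^1$, and $\Delta u=c_d\nu$.

\begin{lemma}\label{lem.lip}
There are constants $\eta,L>0$, depending only on $d$, with the following property. Suppose that $|B\cap\{|\Ri\nu|>A\}|\le\eta|B|$ for every ball $B$ centered at $x$. Then $u(y)\le u(x)+LA|x-y|$ for all $y\in\R^d$.
\end{lemma}

\begin{proof}
Put $m=M\nu(x)<\infty$ and fix $1<s<\frac{d}{d-1}$. Given $B=B(x,r)$, split $\nu$ into its parts inside and outside $4B$. The kernel is locally in $L_s$ and smooth away from the origin, so there is a vector $c_B$ with
$$\big\langle|\Ri\nu-c_B|^s\big\rangle_{2B}^{1/s}\lesssim m.$$
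If $\eta\le\frac12$, the hypothesis gives $|c_B|\lesssim A+m$. H\"older's inequality then yields
$$\langle|\Ri\nu|\rangle_{2B}\le A+C\eta^{1-1/s}(A+m).$$
Testing $\operatorname{div}\Ri\nu=c_d\nu$ against a bump function gives $\nu(B)/r^{d-1}\lesssim\langle|\Ri\nu|\rangle_{2B}$. Taking the supremum in $r$ and choosing $\eta$ small, we get $m\lesssim A$. Hence $\langle|\nabla u|\rangle_B\lesssim A$ for all balls centered at $x$, and so $\langle|u-u(x)|\rangle_{B(x,2r)}\lesssim Ar$. We conclude by the submean inequality on $B(y,r)$ with $r=|x-y|$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thD}]
We start with i). Replacing $\mu$ by $\mu/\lambda$, we may assume that $\lambda=1$. Put $\mathcal{E}=\int\Phi(|\Ri\mu|)\,d\mu$. Let $\chi(t)=t^2/2$ on $[0,1]$ and $\chi(t)=t-1/2$ on $[1,\infty)$, and define $\varphi(\xi)=\chi(\Phi(|\xi|))$ for $\xi\in\R^d$. This function is of class $C^1$ and satisfies
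$$\varphi(\xi)\le\Phi(|\xi|),\qquad|\nabla\varphi|^2\le2\varphi.$$
Moreover, $\varphi(\nabla h)$ is subharmonic whenever $h$ is harmonic. Indeed, $\chi$ is convex and increasing, $\log|\nabla h|$ is subharmonic for $d=2$, and $|\nabla h|^q$ is subharmonic for $d\ge3$ by \cite{SW}.

Among the measures $0\le\nu\le\mu$, minimize
$$I(\nu)=\int\varphi(\Ri\nu)\,d\nu+\|\mu-\nu\|.$$
A minimizer exists, since the densities form a weak-$*$ compact set on which $\nu\mapsto\Ri\nu$ is continuous for locally uniform convergence. From now on $\nu$ denotes a minimizer, so that $I(\nu)\le I(\mu)\le\mathcal{E}$. Consider the vector measure $\tau=\nabla\varphi(\Ri\nu)\,\nu$ and the continuous functions
$$S\tau(x)=\int\frac{x-y}{|x-y|^d}\cdot d\tau(y),\qquad V=\varphi(\Ri\nu)-S\tau.$$
For any Borel set $Z$, the right derivative of $t\mapsto I(\nu-t\nu|_Z)$ at $0$ is $\int_Z(1-V)\,d\nu$, and it must be nonnegative. Hence $V\le1$ on $\supp\nu$. Outside $\supp\nu$ the function $V$ is subharmonic, and it vanishes at infinity. By the maximum principle $V\le1$ on $\R^d$. Choose $A=A(d)$ so that $\varphi(\xi)\ge2$ for $|\xi|\ge A$. Then
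\begin{equation}\label{eq.dual}
S\tau\ge1\quad\mbox{on }\{|\Ri\nu|>A\}.
\end{equation}

Let $\mathcal{S}\tau=S_*\tau+M\tau$, with $S_*$ the maximal truncation of $S$. Splitting $\tau$ at $2B$, we see that $\langle|S\tau|\rangle_B\le C_d\,\mathcal{S}\tau(x)$ for every ball $B$ centered at $x$. Since $\tau$ has a bounded density with compact support, $\mathcal{S}\tau$ is continuous and vanishes at infinity. Thus
$$H=\{\mathcal{S}\tau\ge\eta/C_d\}$$
is compact. By \eqref{eq.dual} and Chebyshev's inequality, lemma \ref{lem.lip} applies at every $x\notin H$. Consequently the function
$$\widetilde u(x)=\sup_{y\in\R^d}\big(u(x+y)-LA|y|\big)$$
coincides with $u$ outside $H$. It is $LA$-Lipschitz, and it is subharmonic as a continuous supremum of subharmonic functions. So $\omega_0=\Delta\widetilde u/c_d$ is a positive measure. As $\widetilde u-u$ is supported in $H$, we have
$$|\Ri\omega_0|=|\nabla\widetilde u|\le LA\ \mbox{ a.e.},\qquad\omega_0=\nu\ \mbox{ on }\R^d\setminus H,\qquad\omega_0(H)=\nu(H).$$

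Now write $\tau=f\omega_0+\tau|_H$, where $f$ equals $\nabla\varphi(\Ri\nu)$ outside $H$ and vanishes on $H$. Note that $\int|\nabla\varphi(\Ri\nu)|^2d\nu\le2\mathcal{E}$. We apply the $L_2$ estimate in \eqref{eq.CZ} to the first summand and the weak type estimate to the second. By the definition of $H$, this gives
$$\nu(H)=\omega_0(H)\lesssim\int|f|^2d\omega_0+|\tau|(H)\lesssim\mathcal{E}+\big(\mathcal{E}\,\nu(H)\big)^{1/2}.$$
Therefore $\nu(H)\lesssim\mathcal{E}$. Take $G=\{d\nu/d\mu\ge\frac12\}\setminus H$ and $\omega=2\omega_0$. Then $\mu|_G\le\omega$ and
$$\mu(\R^d\setminus G)\le2\|\mu-\nu\|+2\nu(H)\lesssim\mathcal{E},$$
which proves i).

We turn to ii). Let $G_\ell$ and $\omega_\ell$ be given by i) for $\lambda=2^\ell$, $\ell\in\mathbb{Z}$. Put $X_\ell=\bigcap_{j\ge\ell}G_j$ and $m_\ell=\mu(\R^d\setminus X_\ell)$. Since $p>q$, we have $\sum_\ell2^{\ell p}\Phi(2^{-\ell}t)\lesssim t^p$ for $t>0$. Hence
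\begin{equation}\label{eq.sum}
\sum_\ell2^{\ell p}m_\ell\lesssim\sum_\ell2^{\ell p}\mu(\R^d\setminus G_\ell)\lesssim\int|\Ri\mu|^pd\mu.
\end{equation}
The sets $X_\ell$ increase to a set of full measure. The growth of $\omega_\ell$ shows that $\mu(X_\ell)\to0$ as $\ell\to-\infty$. So $\mu=\sum_j\mu_j$, where $\mu_j=\mu|_{X_j\setminus X_{j-1}}$ satisfies $\mu_j\le\omega_j$ and $\|\mu_j\|\le m_{j-1}$. We may now estimate
$$\mu\big(\{\mathcal{T}\mu>2^{\ell+1}\}\big)\le m_\ell+\omega_\ell\big(\{\mathcal{T}(\mu|_{\R^d\setminus X_\ell})>2^\ell\}\big)+\omega_\ell\Big(\Big\{\sum_{j\le\ell}\mathcal{T}\mu_j>2^\ell\Big\}\Big)=:m_\ell+\mathrm{I}_\ell+\mathrm{II}_\ell.$$
The weak type estimate for $2^{-\ell}\omega_\ell$ gives $\mathrm{I}_\ell\lesssim m_\ell$.

For $j\le\ell$, the measure $\omega=2^{-j}\omega_j+2^{-\ell}\omega_\ell$ satisfies $\|\Ri\omega\|_\infty\lesssim1$, and $\mu_j=f\omega$ with $0\le f\le2^j$. Using \eqref{eq.CZ} with $s=p+2$, we obtain
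$$\int(\mathcal{T}\mu_j)^s\,d\omega_\ell\lesssim2^\ell\int f^s\,d\omega\le2^\ell\,2^{j(s-1)}m_{j-1}.$$
By the inequalities of Chebyshev and Minkowski,
$$2^{\ell p}\,\mathrm{II}_\ell\lesssim\Big(\sum_{j\le\ell}2^{(j-\ell)/s}\big(2^{jp}m_{j-1}\big)^{1/s}\Big)^s.$$
Young's inequality on $\mathbb{Z}$ then gives $\sum_\ell2^{\ell p}\,\mathrm{II}_\ell\lesssim\sum_\ell2^{\ell p}m_\ell$. Together with \eqref{eq.sum}, this proves $\int(\mathcal{T}\mu)^pd\mu\lesssim\int|\Ri\mu|^pd\mu$.
\end{proof}

\begin{remark}
For a singular measure, theorems \ref{thB}, \ref{thC} and \ref{thD} apply to its mollifications, with constants independent of the mollifier. They cannot be stated with principal values instead. The equilibrium measure of a segment has vanishing principal value Cauchy transform almost everywhere on the segment, while $M\mu>0$. Mollification retains the jump across the segment, which the principal value discards.
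\end{remark}

\begin{remark}
In the plane, theorem \ref{thD} covers every exponent $0<p<\infty$. For $d\ge3$, the restriction $p>\frac{d-2}{d-1}$ comes only from the subharmonicity of $|\nabla h|^q$. We do not know whether it is optimal for positive measures.
\end{remark}

\end{document}
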